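\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Prob}{\mathbf{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{corl}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[thrm]{Remark}

\title[Super-rough covariances at positive temperature]{Super-rough covariances on a random substrate\\ at positive temperature}
\author{Claude}
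\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nearest-neighbor discrete Gaussian model on a uniformly random substrate in an $L\times L$ box pinned along one side. For every inverse temperature $\beta>\pi$, which is the whole predicted super-rough phase, we prove that the covariance between a height on the opposite side and the heights next to the pinned side is larger than its free field value by a factor of order $\log L$. We also prove a law of order $\log^2L$ involving the free energy of a step. In both results the upper and lower bounds have explicit leading constants, which agree as $\beta\to\infty$. The proofs combine an exact sum rule with cluster swapping. The predicted $\log^2L$ growth of the variance of a single height is not proved here.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
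Let $\Lambda\subset\Z^2$ be a finite domain and let $(a_x)_{x\in\Lambda}$ be independent uniform random variables on $[0,1)$, called the \emph{substrate}. The \emph{discrete Gaussian model on a random substrate} is the probability measure on functions $h\in a+\Z^\Lambda$ with weights $\exp(-\frac\beta2\sum_{x\sim y}(h_x-h_y)^2)$ and suitable boundary conditions. It describes a crystal grown layer by layer over a disordered surface. It is also the infinite coupling limit of the random-phase sine-Gordon model. We write $\langle\,\cdot\,\rangle$ for the thermal average with $a$ fixed, and $\E$ for the average over~$a$.

Cardy and Ostlund~\cite{CO82} and Toner and DiVincenzo~\cite{TD90} predicted that such models undergo a \emph{super-roughening} transition, which in our normalization takes place at $\beta=\pi$. For $\beta<\pi$, the surface should behave as the Gaussian Free Field (GFF). For $\beta>\pi$, it should be rougher: on scale $r$ it should resemble a GFF whose variance parameter grows like $\log r$. In a box of size $L$ this has two consequences:
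\begin{itemize}
\item[(a)] the variance of a single height is of order $\log^2L$ rather than $\log L$;
\item[(b)] covariances at distances of order $L$ exceed the Green's function by a factor of order $\log L$.
\end{itemize}
We refer to~\cite{RLW12} for a two-loop renormalization group computation and to~\cite{PRL+12} for a numerical test.

The closest rigorous work is due to Garban and Sep\'ulveda~\cite{GS20}. Extending the method of Fr\"ohlich and Spencer, they proved that at high temperature the variance is at least $c\log L$ for every substrate. The low temperature prediction is recorded as an open problem in~\cite[Appendix~B]{GS20} and by Dario, Harel, and Peled in~\cite[Section~7.1]{DHP21}. We know of no earlier proof, for this model at a fixed positive temperature, that the covariance of heights is not bounded by a constant multiple of the Green's function.

In this paper we prove a form of prediction~(b) for all $\beta>\pi$, with upper and lower bounds of the same order. Our result concerns heights on two opposite sides of a box. It does not settle prediction~(a); see Remark~\ref{rem:limits}.

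The proof uses neither a renormalization group nor an exact solution. We rely on two known tools: the \emph{statistical tilt symmetry}~\cite{SVBO88,HF94} and Sheffield's \emph{cluster swapping}~\cite[Chapter~8]{She05}. They are linked by a sum rule, obtained by raising the boundary by one unit, one vertex at a time, until the model returns to itself. The sum rule says that the covariance of heights is half the amount by which the mean energy of a step drops when the substrate is biased by the thermal covariance. This mean energy is $\pi^{-1}\log L$ without the bias and at most about $\beta^{-1}\log L$ with it, which explains the threshold $\beta=\pi$.

\subsection{Setup and covariance of heights}
Let $L\ge4$ and $\Lambda:=\{1,\dots,L\}^2$. Denote by $x_j:=(j,1)$ the vertices of the bottom row, and attach to each $x_j$, by a single edge, a \emph{pinned} vertex $\bar x_j:=(j,0)$. The other three sides are free. For a function $h$ on the resulting graph, set
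\[
H(h):=\tfrac12\sum\nolimits_{x\sim y}(h_x-h_y)^2,
\]
where each edge is counted once. Given $a\in\R^\Lambda$ and boundary values $b\in\R^L$, let
\[
Z(a,b):=\sum_{h|_\Lambda\in a+\Z^\Lambda,\ h_{\bar x_j}=b_j}e^{-\beta H(h)},\qquad F(a,b):=-\beta^{-1}\log Z(a,b).
\]
The corresponding thermal average is denoted by $\langle\,\cdot\,\rangle_b$, and $\langle\,\cdot\,\rangle:=\langle\,\cdot\,\rangle_0$.

Let $G$ be the Green's function with zero values at the pinned vertices, so that the real-valued field with the same energy has covariance $\beta^{-1}G$. The function $G(x_j,\,\cdot\,)$ is the harmonic measure of $\bar x_j$. Hence,
\begin{equation}\label{eq:sumG}
\sum\nolimits_{j=1}^LG(x_j,w)=1\quad\text{for all}\ \ w\in\Lambda.
\end{equation}
Denote $S:=\sum_{j=1}^Lh_{x_j}$. By~\eqref{eq:sumG}, the covariance of $S$ and $h_w$ in the real-valued field equals $\beta^{-1}$ for every $L$. On a random substrate the heights are still centered, $\E\langle h_x\rangle=0$, but this covariance behaves differently.

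\begin{thrm}\label{thm:heights}
For each $\beta>0$ there exists $C=C(\beta)$ such that, for all $L\ge4$ and all vertices $w$ in the top row of $\Lambda$,
\[
\Big(1-\frac\pi\beta\Big)\frac{\log L}{2\pi}-C\log\log L\ \le\ \E\langle h_wS\rangle\ \le\ \frac{\log L}{2\pi}+C.
\]
In particular, if $\beta>\pi$, then $\max_j\,\E\langle h_wh_{x_j}\rangle/G(x_j,w)\ge c(\beta)\log L$ for all large $L$, where $c(\beta)>0$.
\end{thrm}

\begin{rema}\label{rem:limits}
(i) Theorem~\ref{thm:heights} gives no useful lower bound on $\E\langle h_w^2\rangle$ via the Cauchy--Schwarz inequality, since $\E\langle S^2\rangle\ge L/\beta$ by~\eqref{eq:means} below. One would need a similar estimate for rows in the bulk. There, the role of heights next to the pinned side is played by gradients. Their thermal covariances have no definite sign, and our argument fails.

\smallskip

\noindent(ii) For $\beta\le\pi$ the lower bound carries no information. We do not claim that the model is in a Gaussian phase in this range.
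\end{rema}

\subsection{Fluctuations of the step free energy}
Our second result exhibits the squared logarithm. Let $n:=\lfloor L/2\rfloor$, and split $S=S_-+S_+$ into the sums over $j\le n$ and over $j>n$. For $I\subset\{1,\dots,L\}$, let $\1_I\in\R^L$ be its indicator. Raising the left half of the pinned side by one unit forces a step into the surface, at the free energy cost
\[
F_{\rm step}:=F(a,\1_{\{1,\dots,n\}})-F(a,0).
\]
In the real-valued field this cost is deterministic, and the covariance of $S_-$ and $S_+$ is $O(\log L)$. Below, $\Var$ denotes the variance with respect to the substrate.

\begin{thrm}\label{thm:step}
For each $\beta>0$ there exists $C=C(\beta)$ such that, for all $L\ge4$,
\[
\Big(1-\frac\pi\beta\Big)\frac{\log^2L}{2\pi^2}-C\log L\,\log\log L\ \le\ \Var F_{\rm step}+\E\langle S_-S_+\rangle\ \le\ \frac{\log^2L}{2\pi^2}+C\log L.
\]
\end{thrm}

\begin{rema}
Thus, for $\beta>\pi$ and large $L$, at least one of the two terms exceeds a positive constant times $\log^2L$. Our method determines only their sum.
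\end{rema}

\subsection*{Organization of the paper}
The sum rules are derived in Section~\ref{sec:sumrules}. In Section~\ref{sec:swapping} we bound thermal covariances in terms of step energies; these bounds hold for every substrate. Section~\ref{subsec:proofs} combines the two ingredients to prove Theorems~\ref{thm:heights} and~\ref{thm:step}. The estimates of the Green's function used there are checked in Section~\ref{subsec:green}. Throughout, constants may depend on $\beta$ but not on $L$, on $a$, or on the vertices involved.

\section{Sum rules}\label{sec:sumrules}

\subsection{Statistical tilt symmetry}
The function $\Phi(a):=F(a,0)$ is smooth and $\Z^\Lambda$-periodic, and $\E$ is integration over the torus $\R^\Lambda/\Z^\Lambda$. Let $g_x:=G(x,\,\cdot\,)$, and denote by $\partial_x$ the derivative in the direction $g_x$ on this torus. Set
\[
m_x:=\langle h_x\rangle,\qquad K(x,y):=\beta\big(\langle h_xh_y\rangle-m_xm_y\big).
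\]
If $h$ has zero boundary values, then $H(h+sg_x+tg_y)=H(h)+sh_x+th_y+H(sg_x+tg_y)$. Differentiating the partition function, we obtain
\begin{equation}\label{eq:derivatives}
\partial_x\Phi=m_x,\qquad \partial_x\partial_y\Phi=G(x,y)-K(x,y).
\end{equation}
Derivatives of periodic functions have mean zero. Therefore,
\begin{equation}\label{eq:means}
\E m_x=0,\qquad \E K(x,y)=G(x,y),\qquad \E\langle h_xh_y\rangle=\E[m_xm_y]+\beta^{-1}G(x,y).
\end{equation}
This is the usual form of the statistical tilt symmetry.

Given $b\in\R^L$, let $u_b$ be its harmonic extension, so that $u_b=\sum_jb_jg_{x_j}$ on $\Lambda$, and let $\EE(b):=2H(u_b)$. If $h$ has boundary values $b$, then $H(h)=H(h-u_b)+H(u_b)$. It follows that
\begin{equation}\label{eq:shift}
F(a,b)=\Phi(a-u_b)+\tfrac12\EE(b).
\end{equation}
Define the \emph{symmetrized step energy}
\[
D(b):=F(a,b)+F(a,-b)-2F(a,0).
\]
By~\eqref{eq:shift} and the translation invariance of the uniform measure, $\E D(b)=\EE(b)$. The effect of biasing the substrate by $K(x,y)$ on this mean is measured by
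\begin{equation}\label{eq:Rdef}
\RR_{x,y}(b):=G(x,y)\,\EE(b)-\E[K(x,y)D(b)].
\end{equation}
Finally, for $u\in\R^\Lambda$ put $\rho(u):=\E[\Phi(a)\Phi(a+u)]$. This function is smooth, even, and $\Z^\Lambda$-periodic.

\begin{lmma}\label{lem:basic}
For all $x,y\in\Lambda$ and $b\in\R^L$, we have
\begin{equation}\label{eq:basic}
\E[m_xm_y]+\partial_x\partial_y\rho(u_b)=\tfrac12\RR_{x,y}(b).
\end{equation}
\end{lmma}

\begin{proof}
We have $\partial_x\partial_y\rho(u)=\E[\partial_x\partial_y\Phi(a)\,\Phi(a-u)]$, and this expression is even in $u$ since $\rho$ is. At $u=0$, it equals $-\E[m_xm_y]$ by an integration by parts. Hence, the left-hand side of~\eqref{eq:basic} equals
\[
\tfrac12\E\big[\partial_x\partial_y\Phi(a)\,\big(\Phi(a+u_b)+\Phi(a-u_b)-2\Phi(a)\big)\big].
\]
By~\eqref{eq:derivatives} and~\eqref{eq:shift}, this is $\frac12\E[(G(x,y)-K(x,y))(D(b)-\EE(b))]$. It remains to use $\E K=G$ and $\E D=\EE$.
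\end{proof}

\subsection{Raising the boundary one vertex at a time}
For $s\in[0,L]$, define $b(s)\in[0,1]^L$ by
\[
b(s)_j:=\min\{1,\max\{0,s-j+1\}\}.
\]
Thus $b(j)=\1_{\{1,\dots,j\}}$ for integer $j$, and $\frac{d}{ds}u_{b(s)}=g_{x_j}$ on $\Lambda$ for $s\in(j-1,j)$. Note that $u_{b(0)}\equiv0$ and $u_{b(L)}\equiv1$. In other words, $s\mapsto u_{b(s)}$ is a \emph{closed} path in the torus $\R^\Lambda/\Z^\Lambda$. This is what allows us to eliminate the unknown function $\rho$ from~\eqref{eq:basic}.

\begin{prop}\label{prop:sumrules}
The following identities hold, the first one for every $w\in\Lambda$:
\begin{align}
\E[m_w\langle S\rangle]&=\frac12\sum_{j=1}^L\int_{j-1}^j\RR_{x_j,w}(b(s))\,ds,\label{eq:rule1}\\
\Var F_{\rm step}+\E[\langle S_-\rangle\langle S_+\rangle]&=\frac12\sum_{j\le n<k}\int_{j-1}^j\int_{k-1}^k\RR_{x_j,x_k}(b(t)-b(s))\,dt\,ds.\label{eq:rule2}
\end{align}
\end{prop}

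\begin{proof}
Apply~\eqref{eq:basic} with $x=x_j$, $y=w$, and $b=b(s)$. Integrate over $s\in(j-1,j)$ and sum over $j$. The total contribution of $\rho$ is
\[
\int_0^L\frac{d}{ds}\,\partial_w\rho(u_{b(s)})\,ds=\partial_w\rho(u_{b(L)})-\partial_w\rho(0)=0,
\]
which proves~\eqref{eq:rule1}.

Now let $f(s,t):=\rho(u_{b(t)}-u_{b(s)})$. For $s\in(j-1,j)$ and $t\in(k-1,k)$, we have
\[
\partial_{x_j}\partial_{x_k}\rho(u_{b(t)-b(s)})=-\partial_s\partial_tf(s,t).
\]
Since $\rho$ is even and periodic, the integral of this expression over $[0,n]\times[n,L]$ equals
\[
f(0,L)+f(n,n)-f(n,L)-f(0,n)=2\rho(0)-2\rho(u_{b(n)})=\E\big[(\Phi(a-u_{b(n)})-\Phi(a))^2\big].
\]
The right-hand side is $\Var F_{\rm step}$ due to~\eqref{eq:shift}. Thus, integrating~\eqref{eq:basic} with $x=x_j$, $y=x_k$, and $b=b(t)-b(s)$ gives~\eqref{eq:rule2}.
\end{proof}

\section{Estimates from cluster swapping}\label{sec:swapping}

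\subsection{Swapping two samples}
In this subsection the substrate is fixed. We recall cluster swapping from~\cite[Chapter~8]{She05} and derive the consequences that we need. It is convenient to allow any set $P$ of pinned vertices that contains all $\bar x_j$. We write $Z(c)$ for the partition function with values $c\in\R^P$ on $P$. Adding $1$ to all heights shows that $Z(c+1)=Z(c)$.

Consider a pair $(f,f')$ of configurations with weight $e^{-\beta H(f)-\beta H(f')}$, and denote $d:=|f-f'|$ and $\sigma:=\sign(f-f')$. Since $H(f)+H(f')=\frac12H(f+f')+\frac12H(\sigma d)$, this weight has the form
\[
W(f+f',d)\prod\nolimits_{x\sim y}\exp\big(\beta d_xd_y\1[\sigma_x=\sigma_y]\big)
\]
for some function $W$. As in~\cite{ES88}, declare each edge $xy$ with $\sigma_x=\sigma_y\ne0$ \emph{open} with probability $1-e^{-\beta d_xd_y}$, independently. All other edges are closed. The sign $\sigma$ is then constant on each open cluster, and a triple consisting of $f$, $f'$, and the set of open edges has weight
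\[
W(f+f',d)\prod\nolimits_{xy\text{ open}}\big(e^{\beta d_xd_y}-1\big).
\]
Therefore, exchanging $f$ and $f'$ on any union of open clusters preserves the weight. We use $\leftrightarrow$ for connections by open paths. The joint law of two independent samples and their open edges is denoted by $\Prob$, and expectations under it are again denoted by brackets.

\begin{lmma}\label{lem:swap}
Let $h,h'$ be independent samples with the same pinned values $c$, and let $N:=h-h'$.

\noindent\textup{(i)} With open edges defined for the pair $(h,h')$, the thermal covariance satisfies
\[
\Cov(h_x,h_y)=\tfrac12\big\langle N_xN_y\1[x\leftrightarrow y]\big\rangle\ge0.
\]
\textup{(ii)} With open edges defined for the pair $(h,h'+1)$, for each $I\subset P$ we have
\[
Z(c+\1_I)\,Z(c-\1_I)=Z(c)^2\,\Prob[\,I\not\leftrightarrow P\smallsetminus I\,].
\]
\textup{(iii)} For each unpinned vertex $x$, the law of $N_x$ is symmetric and log-concave on $\Z$.
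\end{lmma}

\begin{proof}
(i) We have $\Cov(h_x,h_y)=\frac12\langle N_xN_y\rangle$. Pinned vertices have $d=0$, so no open edge is incident to them. If $x\not\leftrightarrow y$, then swapping the cluster of $x$ reverses the sign of $N_xN_y$. If $x\leftrightarrow y$, then $N_xN_y\ge0$.

(ii) The pair $(h,h'+1)$ has pinned values $(c,c+1)$ and total weight $Z(c)^2$. On the event $I\not\leftrightarrow P\smallsetminus I$, swap all clusters that meet $I$. This produces a triple with pinned values $(c+\1_I,\,c+1-\1_I)$. In every triple with these pinned values, $\sigma=1$ on $I$ and $\sigma=-1$ on $P\smallsetminus I$, so that $I\not\leftrightarrow P\smallsetminus I$ holds automatically. Hence, the swap is a weight-preserving bijection onto all such triples, and their total weight is $Z(c+\1_I)Z(c-\1_I)$.

(iii) Add $x$ to $P$ and apply (ii) with $I=\{x\}$. This shows that the law of $h_x$ is log-concave on $a_x+\Z$. Convolutions of log-concave sequences are log-concave.
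\end{proof}

From now on, $P=\{\bar x_1,\dots,\bar x_L\}$, and we identify it with $\{1,\dots,L\}$. Items (i) and (ii) show that
\begin{equation}\label{eq:positivity}
K(x,y)\ge0\qquad\text{and}\qquad D(\1_I)\ge0.
\end{equation}

\subsection{Thermal covariances and step energies}
We first show that fractional boundary values in Proposition~\ref{prop:sumrules} can be replaced by integer ones.

\begin{lmma}\label{lem:rounding}
For all $b,b'\in[0,1]^L$, we have $|\RR_{x,y}(b)-\RR_{x,y}(b')|\le4G(x,y)\,\|b-b'\|_1$.
\end{lmma}

\begin{proof}
Since $\partial F(a,b)/\partial b_j=b_j-\langle h_{x_j}\rangle_b$, we have
\[
\partial D(b)/\partial b_j=2b_j-\big(\langle h_{x_j}\rangle_b-\langle h_{x_j}\rangle_{-b}\big).
\]
The derivative of $\langle h_{x_j}\rangle_b$ in $b_k$ is $\beta$ times a thermal covariance, which is nonnegative by Lemma~\ref{lem:swap}(i). Also, $\langle h_{x_j}\rangle_{b+1}=\langle h_{x_j}\rangle_b+1$. As $-b\le b\le-b+2$, the difference in parentheses belongs to $[0,2]$. Thus $|D(b)-D(b')|\le2\|b-b'\|_1$ for every substrate, and the same bound holds for $\EE=\E D$. The claim follows from~\eqref{eq:Rdef}, since $K\ge0$ and $\E K=G$.
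\end{proof}

We say that vertices $x,y\in\Lambda$ \emph{block} a set $I\subset\{1,\dots,L\}$ if every path in $\Lambda$ from $x$ to $y$ shares a vertex with every path in $\Lambda$ from $\{x_i:i\in I\}$ to $\{x_i:i\notin I\}$. The next proposition says that, in this situation, a large step energy forces a small thermal covariance.

\begin{prop}\label{prop:blocking}
Assume that $x,y$ block $I$, and let $\lambda:=\beta D(\1_I)$. Then, for every substrate,
\[
K(x,y)\le C\big(1+K(x,x)+K(y,y)\big)(1+\lambda)^2e^{-\lambda}.
\]
\end{prop}

\begin{proof}
Let $h,h'$ be independent samples with zero boundary values, and $N=h-h'$. Denote by $A$ the event that $N\ge1$ along some path in $\Lambda$ from $x$ to $y$. The integer-valued function $N$ has a constant nonzero sign along an open path of the pair $(h,h')$. Hence, Lemma~\ref{lem:swap}(i) and the symmetry $N\mapsto-N$ give
\begin{equation}\label{eq:KA}
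K(x,y)\le\beta\langle N_xN_y\1_A\rangle\le\tfrac\beta2\langle(N_x^2+N_y^2)\1_A\rangle.
\end{equation}

Now consider the open edges of the pair $(h,h'+1)$. At pinned vertices we have $h<h'+1$. Thus, an open path that starts from a pinned vertex visits only vertices with $N\le0$. Since $x,y$ block $I$, on the event $A$ no open path joins $I$ to $P\smallsetminus I$. By Lemma~\ref{lem:swap}(ii),
\begin{equation}\label{eq:PA}
\Prob[A]\le Z(a,\1_I)Z(a,-\1_I)/Z(a,0)^2=e^{-\lambda}.
\end{equation}

It remains to control the factors $N_x^2$ and $N_y^2$ in~\eqref{eq:KA}. By Lemma~\ref{lem:swap}(iii), the sequence $T(k):=\Prob[N_x\ge k]$ is log-concave and $T(0)\ge\frac12$. Let $k_0:=\lceil2\langle N_x^2\rangle^{1/2}\rceil\ge1$. Chebyshev's inequality and symmetry give $T(k_0)\le\frac18$. Therefore, $T(pk_0)\le4^{-p}$ for all integers $p\ge0$, and so $\Prob[|N_x|>t]\le8e^{-t/k_0}$ for all $t\ge0$. Together with~\eqref{eq:PA}, this yields
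\[
\langle N_x^2\1_A\rangle\le\int_0^\infty2t\min\{e^{-\lambda},8e^{-t/k_0}\}\,dt\le Ck_0^2(1+\lambda)^2e^{-\lambda}.
\]
Finally, $\langle N_x^2\rangle=2K(x,x)/\beta$, so $k_0^2\le C(1+K(x,x))$. The same argument applies to $N_y$.
\end{proof}

\begin{corl}\label{cor:biased}
If $x,y$ block $I$, then for every $\tau\ge1$ we have
\[
0\ \le\ \E[K(x,y)D(\1_I)]\ \le\ \beta^{-1}\tau\,G(x,y)+C\big(1+G(x,x)+G(y,y)\big)\tau^3e^{-\tau}.
\]
\end{corl}

\begin{proof}
The lower bound follows from~\eqref{eq:positivity}. On the event $\lambda\le\tau$, we bound $D(\1_I)$ by $\tau/\beta$. On the event $\lambda>\tau$, we use Proposition~\ref{prop:blocking} and the inequality $\lambda(1+\lambda)^2e^{-\lambda}\le C\tau^3e^{-\tau}$. In both cases the remaining expectation is given by $\E K=G$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:heights} and Theorem~\ref{thm:step}}

\subsection{Evaluation of the sum rules}\label{subsec:proofs}
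For $0\le j\le k\le L$, denote $I_{jk}:=\{j+1,\dots,k\}$. We use the following deterministic estimates, whose proof is postponed to Section~\ref{subsec:green}.

\begin{lmma}\label{lem:green}
\textup{(i)} If $w$ is in the top row, then $G(x_j,w)\le C/L$ and $G(w,w)\le C\log L$. Moreover, $G(x_j,x_j)\le1$.

\noindent\textup{(ii)} If $j\le n<k$ and $r:=k-j$, then $G(x_j,x_k)=(\pi r^2)^{-1}+O(r^{-3}+L^{-2})$.

\noindent\textup{(iii)} We have $\EE(\1_{I_{jk}})=O(\log L)$ for all $j\le k$, and
\begin{align*}
\EE(\1_{I_{0k}})&=\tfrac1\pi\log(1+\min\{k,L-k\})+O(1)&&\text{if}\ \ 0\le k\le L,\\
\EE(\1_{I_{jk}})&=\tfrac2\pi\log(k-j)+O(1)&&\text{if}\ \ \tfrac14L\le j<k\le\tfrac34L.
\end{align*}
\end{lmma}

\begin{proof}[Proof of Theorem~\ref{thm:heights}]
Put $I_j:=I_{0,j-1}$, so that $\|b(s)-\1_{I_j}\|_1\le1$ for $s\in[j-1,j]$. Combining~\eqref{eq:means}, \eqref{eq:rule1}, Lemma~\ref{lem:rounding}, and~\eqref{eq:sumG}, we obtain
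\begin{equation}\label{eq:main1}
\E\langle h_wS\rangle=\frac12\sum_{j=1}^LG(x_j,w)\,\EE(\1_{I_j})-\frac12\sum_{j=1}^L\E[K(x_j,w)D(\1_{I_j})]+O(1).
\end{equation}
By~\eqref{eq:sumG} and items (i) and (iii) of Lemma~\ref{lem:green}, the first sum differs from $\frac1\pi\log L$ by at most
\[
C+\frac CL\sum_{k=0}^{L-1}\log\frac{L}{1+\min\{k,L-k\}}=O(1).
\]

The vertices $x_j,w$ block $I_j$. Indeed, consider a path from $x_i$ to $x_k$ with $i<j\le k$. If $k=j$, then it contains $x_j$. If $k>j$, then $x_i,x_j,x_k,w$ appear in this cyclic order on the boundary of the square, and by planarity this path meets every path from $x_j$ to $w$. We can thus apply Corollary~\ref{cor:biased} with $\tau:=\log L+4\log\log L$. Using~\eqref{eq:sumG} and Lemma~\ref{lem:green}(i) once more, we get
\[
0\le\sum_{j=1}^L\E[K(x_j,w)D(\1_{I_j})]\le\frac\tau\beta+CL\log L\cdot\tau^3e^{-\tau}\le\frac{\log L}\beta+C\log\log L.
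\]
Substituting these estimates into~\eqref{eq:main1} gives both inequalities. The last assertion of the theorem follows since, by~\eqref{eq:sumG}, $\E\langle h_wS\rangle$ is a weighted average of the ratios $\E\langle h_wh_{x_j}\rangle/G(x_j,w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
All sums over $j,k$ below are taken over $j\le n<k$. We write $r:=k-j$ and $G_{jk}:=G(x_j,x_k)$. For a given $r$ there are at most $r$ such pairs. If $r\le\frac14L-1$, then there are exactly $r$ of them, and they satisfy $\frac14L\le j<k\le\frac34L$. By Lemma~\ref{lem:green}(ii), the pairs with $r>\frac14L-1$ contribute $O(1)$ to $\sum G_{jk}$, and
\begin{equation}\label{eq:sums}
\sum_{j,k}G_{jk}=O(\log L),\qquad\sum_{j,k}G_{jk}\log r=\frac{\log^2L}{2\pi}+O(\log L).
\end{equation}
For $s\in[j-1,j]$ and $t\in[k-1,k]$, the vector $b(t)-b(s)$ belongs to $[0,1]^L$ and lies within $\ell^1$-distance $2$ of $\1_{I_{jk}}$. Hence, \eqref{eq:means}, \eqref{eq:rule2}, and Lemma~\ref{lem:rounding} give
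\[
\Var F_{\rm step}+\E\langle S_-S_+\rangle=\frac12\sum_{j,k}G_{jk}\,\EE(\1_{I_{jk}})-\frac12\sum_{j,k}\E[K(x_j,x_k)D(\1_{I_{jk}})]+O(\log L).
\]
By Lemma~\ref{lem:green}(iii) and~\eqref{eq:sums}, the first sum equals $\pi^{-2}\log^2L+O(\log L)$.

As above, planarity shows that $x_j,x_k$ block $I_{jk}$. Apply Corollary~\ref{cor:biased} with $\tau_r:=2\log r+4\log\log L$. The second sum is then nonnegative and at most
\[
\frac1\beta\sum_{j,k}G_{jk}\tau_r+C\sum_{r=1}^Lr\,\tau_r^3e^{-\tau_r}\le\frac{\log^2L}{\pi\beta}+C\log L\,\log\log L.
\]
This gives both inequalities.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:green}}\label{subsec:green}
For $\theta\in[0,2\pi]$, define $\gamma(\theta)\ge0$ by $\sinh\frac\gamma2=\sin\frac\theta2$. Let $\theta_l:=\pi l/L$ and $\gamma_l:=\gamma(\theta_l)$. For $0\le l<L$, we have $\gamma_l\ge cl/L$ and $\gamma_l=\theta_l+O(\theta_l^3)$. The functions
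\[
\phi_0(j):=L^{-1/2},\qquad\phi_l(j):=(2/L)^{1/2}\cos\big(\theta_l(j-\tfrac12)\big),\quad1\le l<L,
\]
form an orthonormal basis of $\R^L$. Separation of variables gives
\begin{equation}\label{eq:explicit}
G(x_j,(i,y))=\sum_{l=0}^{L-1}\phi_l(j)\phi_l(i)\,\frac{\cosh(\gamma_l(L+\frac12-y))}{\cosh(\gamma_l(L+\frac12))}.
\end{equation}

(i) For $y=L$, the ratio in~\eqref{eq:explicit} is at most $2e^{-cl}$, whence $G(x_j,w)\le C/L$. The value $G(w,w)$ is the effective resistance between $w$ and the pinned vertices. It is $O(\log L)$ by the standard bound on the resistance between two vertices of a square box. The bound $G(x_j,x_j)\le1$ follows from~\eqref{eq:sumG}.

\smallskip

(ii) For $y=1$, the ratio in~\eqref{eq:explicit} equals
\[
q_l:=e^{-\gamma_l}+\big(1-\tanh(\gamma_l(L+\tfrac12))\big)\sinh\gamma_l=e^{-\gamma_l}+O(\theta_le^{-cl}).
\]
Replacing $q_l$ by $e^{-\gamma_l}$ changes the sum by $O(L^{-2})$. By the product formula for cosines and Poisson summation,
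\[
\sum_{l=0}^{L-1}\phi_l(j)\phi_l(k)e^{-\gamma_l}=\sum_{p\in\Z}\big(\kappa(k-j+2Lp)+\kappa(j+k-1+2Lp)\big),
\]
where $\kappa(m):=\frac1{2\pi}\int_0^{2\pi}e^{-\gamma(\theta)}e^{im\theta}d\theta$. (The two terms with frequency $\theta=\pi$ cancel, since $k-j$ and $j+k-1$ have opposite parities.) The function $e^{-\gamma}$ is smooth on $[0,2\pi]$. It equals $1$ at both endpoints, where its derivatives are $-1$ and $1$, respectively. Integration by parts gives $\kappa(m)=(\pi m^2)^{-1}+O(|m|^{-3})$. If $j\le n<k$, then all arguments of $\kappa$ other than $k-j$ are at least $\frac12L$ in absolute value. Their total contribution is $O(L^{-2})$.

\smallskip

(iii) Summation by parts and~\eqref{eq:explicit} give
\[
\EE(b)=\sum_{j=1}^Lb_j\big(b_j-u_b(x_j)\big)=\sum_{l=1}^{L-1}(b\cdot\phi_l)^2(1-q_l).
\]
Here $1-q_l=\theta_l(1+O(\theta_l+e^{-cl}))$. For $b=\1_{I_{jk}}$, we have
\[
b\cdot\phi_l=\Big(\frac2L\Big)^{1/2}\,\frac{\sin k\theta_l-\sin j\theta_l}{2\sin(\theta_l/2)},\qquad\text{so that}\qquad\EE(\1_{I_{jk}})=\frac2\pi\sum_{l=1}^{L-1}\frac{(\sin k\theta_l-\sin j\theta_l)^2}{l}+O(1).
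\]
For $m\in\Z$, denote $\ell(m):=\log(1+\dist(m,2L\Z))$. We use the elementary estimate
\[
\sum_{l=1}^{L-1}\frac{1-\cos m\theta_l}{l}=\ell(m)+O(1).
\]
To see it, let $\delta:=\dist(m,2L\Z)\ge1$, the case $\delta=0$ being trivial. The terms with $l\le L/\delta$ contribute $O(1)$. For $l>L/\delta$, the cosines contribute $O(1)$ by Abel summation, and the remaining harmonic sum is $\log\delta+O(1)$. Expanding the square, we conclude that
\[
\EE(\1_{I_{jk}})=\tfrac2\pi\big(\ell(k-j)+\tfrac12\ell(2j)+\tfrac12\ell(2k)-\ell(j+k)\big)+O(1).
\]
All three claims of item (iii) follow from this formula.\qed

\begin{thebibliography}{SVBO88}

\bibitem[CO82]{CO82}
John L. Cardy and Stellan Ostlund.
Random symmetry-breaking fields and the XY model.
{\em Phys. Rev. B}, 25:6899--6909, 1982.

\bibitem[DHP21]{DHP21}
Paul Dario, Matan Harel, and Ron Peled.
Random-field random surfaces.
arXiv:2101.02199, 2021.

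\bibitem[ES88]{ES88}
Robert G. Edwards and Alan D. Sokal.
Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm.
{\em Phys. Rev. D}, 38:2009--2012, 1988.

\bibitem[GS20]{GS20}
Christophe Garban and Avelio Sep\'ulveda.
Statistical reconstruction of the Gaussian free field and KT transition.
arXiv:2002.12284, 2020.

\bibitem[HF94]{HF94}
Terence Hwa and Daniel S. Fisher.
Vortex glass phase and universal susceptibility variations in planar array of flux lines.
{\em Phys. Rev. Lett.}, 72:2466--2469, 1994.

\bibitem[PRL+12]{PRL+12}
Anthony Perret, Zoran Ristivojevic, Pierre Le Doussal, Gr\'egory Schehr, and Kay J. Wiese.
Super-rough glassy phase of the random field XY model in two dimensions.
{\em Phys. Rev. Lett.}, 109:157205, 2012.

\bibitem[RLW12]{RLW12}
Zoran Ristivojevic, Pierre Le Doussal, and Kay J. Wiese.
Super-rough phase of the random-phase sine-Gordon model: Two-loop results.
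{\em Phys. Rev. B}, 86:054201, 2012.

\bibitem[She05]{She05}
Scott Sheffield.
{\em Random surfaces}.
Ast\'erisque 304, 2005.

\bibitem[SVBO88]{SVBO88}
U. Schulz, J. Villain, E. Br\'ezin, and H. Orland.
Thermal fluctuations in some random field models.
{\em J. Stat. Phys.}, 51:1--27, 1988.

\bibitem[TD90]{TD90}
John Toner and David P. DiVincenzo.
Super-roughening: A new phase transition on the surfaces of crystals with quenched bulk disorder.
{\em Phys. Rev. B}, 41:632--650, 1990.

\end{thebibliography}
\end{document}
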